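\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Row}{\mathsf{Row}}
\newcommand{\bZ}{\overline{Z}}
\newcommand{\bR}{\overline{R}}
\DeclareMathOperator{\sign}{sign}
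\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hardness of sampling and solving the Binary Perceptron\\ from Learning With Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no polynomial-time algorithm can approximately sample, even in Wasserstein distance, from the solutions of the symmetric or asymmetric binary perceptron with Gaussian disorder, at any margin and any positive constraint density. This assumes that polynomial-time algorithms cannot find the binary secret of a Learning With Errors (LWE) instance much more often than by guessing. Under the standard LWE assumption alone, and hence under the worst-case hardness of lattice problems, we prove two further results for the symmetric model. Sequential samplers and the denoising step of diffusion samplers fail at every density, and finding any solution at all is hard within $O(\log n)$ constraints of capacity. In particular, it is hard to find a minimum-discrepancy signing of a Gaussian matrix of any fixed aspect ratio.
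\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the computational cost of drawing a uniformly random solution of a binary perceptron. Let $\alpha>0$ and $m=\lfloor\alpha n\rfloor$, and let $G=(g_a)_{a=1}^m$ be independent standard Gaussian vectors in $\R^n$. Write $\Sigma_n=\{-1,+1\}^n$. The set of solutions is
\begin{equation}
S(G)=\big\{x\in\Sigma_n \,:\, \langle g_a,x\rangle/\sqrt n\in U \ \text{ for all } 1\le a\le m\big\},
\end{equation}
and $\mu_G$ denotes the uniform measure on it. The Symmetric Binary Perceptron (SBP) of~\cite{APZ19} has $U=[-\kappa,\kappa]$ with $\kappa>0$. The classical Asymmetric Binary Perceptron (ABP) has $U=(-\infty,\kappa]$ with $\kappa\in\R$, up to a change of sign.

The SBP has solutions with high probability (whp) when $\alpha<\alpha_{\SAT}(\kappa)=-\log 2/\log\P(|Z|\le\kappa)$, where $Z\sim N(0,1)$, and whp has none when $\alpha>\alpha_{\SAT}(\kappa)$~\cite{PX21,ALS21}. In both models, and at every density, a typical solution is at linear distance from all other solutions~\cite{PX21,ALS21,GL26}. Nevertheless, efficient algorithms find solutions when the density is small~\cite{KR98,BS20,ALS22,LSZ25}.

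El Alaoui and Gamarnik~\cite{EG25} proved that stable algorithms and shallow circuits cannot sample from $\mu_G$ in the SBP at any density. They conjectured that the same is true of all polynomial-time algorithms. Later work gave lower bounds for finding isolated solutions by stable algorithms~\cite{GHLS26} and by online algorithms~\cite{LS26}. Lower bounds for such classes do not settle the conjecture: there are random models which can be sampled efficiently although all stable samplers fail~\cite{ZSSJ26}.

Hardness for all efficient algorithms has been obtained from lattice problems, but far from the regime above. The reductions of Vafa and Vaikuntanathan~\cite{VV25} and of Bogdanov, Rosen, Vafa and Vaikuntanathan~\cite{BRVV25} need a margin $\kappa\ll n^{-1/2}$, where solutions exist only if $m/n\to0$. It is asked in~\cite{VV25} whether lattice problems give hardness when $m$ is proportional to $n$, and whether they give hardness for the ABP.

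We prove three results with constant $\kappa$ and $m$ proportional to $n$. They rest on the hardness of Learning With Errors (LWE).
\begin{itemize}
\item[(a)] In the SBP and the ABP, at every margin and every density, the output law of every polynomial-time algorithm is at Wasserstein distance $\Omega(\sqrt n)$ from $\mu_G$ (Theorem~\ref{thm:main}). This is the conjecture of~\cite{EG25} for Gaussian disorder. We assume that no polynomial-time algorithm finds an $n$-bit LWE secret with probability $2^{-n}\exp(n^{1/2-\gamma})$, for some $\gamma>0$.
\item[(b)] Under the standard LWE assumption, no polynomial-time algorithm finds a solution of the SBP when $m\ge\alpha_{\SAT}(\kappa)n-C\log n$, for any $\kappa$ and $C$. For large $C$ this range contains values of $m$ at which solutions exist whp. It follows that minimizing $\|Gx\|_\infty$ over $\Sigma_n$ is hard for every $\alpha>0$ (Corollary~\ref{cor:search}).
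\item[(c)] Under the standard LWE assumption, at every density of the SBP below $\alpha_{\SAT}(\kappa)$, sequential sampling fails and the drift of the diffusion sampler cannot be approximated accurately (Corollary~\ref{cor:samplers}). The subroutines estimating the marginals or the drift need not be stable.
\end{itemize}
Standard LWE follows from the worst-case hardness of approximating the shortest vector problem within polynomial factors. So (b) is a worst-case to average-case reduction for the perceptron in the proportional regime. Some cryptographic assumption is needed for (a). The measure $\mu_G$ is the posterior of a planted solution, and if one-way functions did not exist it could be sampled in the SBP for infinitely many $n$, by~\cite{IL89} and Lemma~\ref{lem:known}(i) below.

The proofs use the discontinuity of the constraint. A typical solution has about $\eps\sqrt n$ constraints with $\kappa\sqrt n-\eps\le\langle g_a,x\rangle\le\kappa\sqrt n$, and none beyond $\kappa\sqrt n$. We turn LWE samples with secret $x$ into Gaussian vectors in which a little of the mass of $\langle g,x\rangle$ has been moved from just outside this boundary to just inside it. The likelihood ratio of this perturbation is $\exp(n^{1/2-o(1)})$ at \emph{any} typical solution. An algorithm which finds typical solutions therefore guesses the secret unusually well. This gives (a), once we show that a typical solution can be recovered by linear programming from any nearby point. For (b) and (c) we draw the LWE vectors from a pseudorandom distribution of approximately low rank, under which the perturbation reveals almost nothing about $x$. A planted solution then appears to have more entropy than it really has.

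Several ingredients come from earlier work. The conversion of LWE samples into periodically modulated Gaussians is from~\cite{BRST21,GVV22}, and a mixture over periods was used in~\cite{DKMR22} for learning halfspaces. The low-rank replacement is the lossy argument of~\cite{GKPV10}. The relation between pseudoentropy and conditional sampling is studied in general in~\cite{VZ12,ABL26}. The failure of diffusion on the binary perceptron was predicted with the replica method in~\cite{DSBL25}.

Our results have three limitations. The assumption in (a) is not known to follow from standard LWE, and we do not know how to prove (a) from the latter. Result (b) covers only a narrow window below capacity, whereas search is believed to be hard on an interval of densities~\cite{GKPX22}. Finally, the reductions use the low-order digits of the Gaussian entries, so they do not apply to Rademacher disorder. We leave these three points as open problems.

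\section{Tightness of typical solutions}\label{sec:structure}

This section is unconditional and applies to both models. We show that a typical solution nearly violates many constraints, and that it can be decoded from any point near it. Throughout the paper we fix $\gamma\in(0,1/4)$ and write
\begin{equation}
K=\kappa\sqrt n,\qquad \eps=n^{-\gamma/2},\qquad \Delta=n^{1/2-\gamma}.
\end{equation}
We let $\mu_G$ be the zero measure when $S(G)=\emptyset$, and we write $d_H$ for the Hamming distance. The letters $c,C$ denote positive constants independent of $n$, and $n$ is always taken large.

We describe algorithms in real arithmetic, with the parameters of the model available to them. A polynomial-time algorithm reads polynomially many digits of its input. Our reductions can generate these digits with error $2^{-2n}$ in total variation, which affects none of the estimates.

\begin{definition}
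A solution $x\in S(G)$ is \emph{tight} if $K-\eps/2\le\langle g_a,x\rangle\le K$ for at least $\Delta\log n$ indices $a$. The set of tight solutions is denoted by $T(G)$.
\end{definition}

\begin{theorem}\label{thm:structure}
Consider the SBP or the ABP with any $\alpha>0$.
\begin{itemize}
\item[(i)] We have $\E\,\mu_G\big(S(G)\setminus T(G)\big)\le e^{-\Delta}$.
\item[(ii)] There are $\delta=\delta(\alpha,U)>0$ and a deterministic polynomial-time algorithm $\Dec$ such that the set
\[
D(G)=\big\{x\in S(G)\,:\,\Dec(G,y)=x\ \text{ for all } y\in\Sigma_n \text{ with } d_H(x,y)\le\delta n\big\}
\]
satisfies $\E\,\mu_G\big(S(G)\setminus D(G)\big)\to0$.
\end{itemize}
\end{theorem}

\paragraph{Adding constraints}
The ABP is far from its planted version, so we argue directly. The next lemma uses only the fact that a new constraint cannot create solutions. Gong and Li~\cite{GL26} used this monotonicity, through Poissonization and the FKG inequality, to prove that typical solutions are isolated. The lemma is a lower-tail version of their estimate.

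\begin{lemma}\label{lem:count}
For each $x\in\Sigma_n$, let $B_x\subseteq\{g\in\R^n:\langle g,x\rangle/\sqrt n\in U\}$ be a deterministic set of Gaussian measure at least $\rho>0$. Let $N_x(G)$ be the number of rows of $G$ in $B_x$. Then
\[
\E\,\mu_G\big\{x: N_x(G)\le m\rho/4\big\}\le 2^{1-m\rho/4}.
\]
\end{lemma}

\begin{proof}
Let $G_M$ consist of the first $M$ terms of an infinite sequence of Gaussian rows, and let $P_M(j)=\E\,\mu_{G_M}\{x:N_x(G_M)=j\}$. By exchangeability of the rows,
\[
(j+1)P_{M+1}(j+1)=(M+1)\,\E\sum_{x\in S(G_M)}\frac{\one\{N_x(G_M)=j,\ g_{M+1}\in B_x\}}{|S(G_{M+1})|}\ \ge\ (M+1)\rho\,P_M(j),
\]
where $0/0=0$ and we used $|S(G_{M+1})|\le|S(G_M)|$. Let $r=\lfloor m\rho/4\rfloor$. For $j\le r$, applying this $r$ times gives
\[
P_m(j)\le\Big(\frac{2r}{m\rho}\Big)^rP_{m+r}(j+r)\le 2^{-r}P_{m+r}(j+r).
\]
We sum over $j\le r$ and use $\sum_jP_{m+r}(j)\le1$.
\end{proof}

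\subsection{Proof of Theorem~\ref{thm:structure}}

For part (i), take $B_x=\{g:K-\eps/2\le\langle g,x\rangle\le K\}$. Its measure is at least $\rho=c\eps/\sqrt n$, so $m\rho/4$ is of order $n^{1/2-\gamma/2}\gg\Delta\log n$. The claim follows from Lemma~\ref{lem:count}.

\paragraph{The decoder.}
We turn to part (ii). As in one-bit compressed sensing~\cite{PV13}, we use an $\ell_1$ relaxation. Start with $d=\lfloor\delta n\rfloor$. While $d\ge1$, find by linear programming a point $z\in\R^n$ with
\begin{equation}\label{eq:lp}
\|z-y\|_1\le 2d,\qquad \langle g_a,z\rangle\le K+\tfrac12\ \ \text{for all } a,
\end{equation}
and replace $y$ by $\sign(z)$ and $d$ by $\lfloor d/2\rfloor$. Return $y$ when $d=0$ or when~\eqref{eq:lp} is infeasible.

Call $x\in S(G)$ \emph{rigid} if for every integer $1\le d\le\delta n$ and every $v\in\R^n$,
\begin{equation}\label{eq:rigid}
\|v\|_1\le4d\ \text{ and }\ \|v\|_2^2>d/2\quad\Longrightarrow\quad \max_a\,\langle g_a,x+v\rangle>K+1 .
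\end{equation}
Suppose that $x$ is rigid and $d_H(x,y)\le d$. Then $x$ satisfies~\eqref{eq:lp}. Any $z$ satisfying~\eqref{eq:lp} has $\|z-x\|_1\le4d$, and hence $\|z-x\|_2^2\le d/2$. Each coordinate with $\sign(z_i)\ne x_i$ contributes at least $1$ to $\|z-x\|_2^2$, so $d_H(x,\sign(z))\le\lfloor d/2\rfloor$. By induction, every rigid solution lies in $D(G)$. It remains to show that most solutions are rigid when $\delta$ is small.

\paragraph{A finite set of directions.}
For $1\le d\le\delta n$, let $\tau=(d/n)^{1/3}$ and
\[
V_d=\big\{w\in\tau\Z^n\,:\,\|w\|_1\le16d,\ \|w\|_2^2\ge d/8\big\}.
\]
At most $\binom{2n+M}{M}$ points of $\Z^n$ have $\ell_1$ norm at most $M$. Since $16d/\tau=16n\tau^2$, we get $\log|V_d|\le Cn\tau^2\log(1/\tau)$. For $w\in V_d$ define
\[
B_{x,d,w}=\big\{g\,:\,K-\sqrt d\le\langle g,x\rangle\le K,\ \ \langle g,w\rangle>3\sqrt d\big\}.
\]
For small $\delta$, the first condition implies $\langle g,x\rangle/\sqrt n\in U$, and it has probability at least $c\sqrt{d/n}=c\tau^{3/2}$. Given a value of $\langle g,x\rangle$ in this range, $\langle g,w\rangle$ is Gaussian. Its mean is at most $16d(|\kappa|+1)/\sqrt n\le\sqrt d$ in absolute value, and its variance is at least $d/8-256d^2/n\ge d/9$. So $B_{x,d,w}$ has measure at least $4c_0\tau^{3/2}$, with $c_0=c_0(\kappa)>0$.

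Call $x$ \emph{good} if, for every $d\le\delta n$ and every $w\in V_d$, more than $c_0\tau^{3/2}m$ rows of $G$ lie in $B_{x,d,w}$. We have $\tau^2\log(1/\tau)=o(\tau^{3/2})$ as $\tau\to0$. For small $\delta$, Lemma~\ref{lem:count} and a union bound therefore give
\[
\E\,\mu_G\{x\text{ is not good}\}\le\sum_{1\le d\le\delta n}|V_d|\,2^{1-c_0\tau^{3/2}m}\le\sum_{1\le d\le\delta n}e^{-c\sqrt{nd}}\longrightarrow0 .
\]

\paragraph{Rounding.}
With high probability, $\sum_ag_{ai}^4\le4m$ for every column $i$. Indeed, this sum has mean $3m$ and fourth central moment $O(m^2)$, so each column fails with probability $O(m^{-2})$. We show that on this event every good solution $x$ is rigid.

Let $d$ and $v$ satisfy the hypothesis of~\eqref{eq:rigid}. Following Maurey's empirical method, round each $v_i$ independently to one of the two nearest multiples of $\tau$, so that the resulting vector $w$ has mean $v$. Put $r=w-v$. With expectations taken over the rounding only, we have $\E|w_i|=|v_i|$, $|r_i|\le\tau$ and $\E r_i^2\le\tau|v_i|$. Thus $\E\|w\|_1\le4d$ and $\E\|r\|_2^2\le4\tau d$. By Cauchy--Schwarz,
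\[
\E\langle g_a,r\rangle^4\le3\Big(\tau\sum_i|v_i|g_{ai}^2\Big)^2+\tau^3\sum_i|v_i|g_{ai}^4\le13\,\tau^2d\sum_i|v_i|g_{ai}^4 .
\]
The sum of the right-hand side over $a$ is at most $208\tau^2d^2m$. So the expected number of rows with $|\langle g_a,r\rangle|>\sqrt d$ is at most $208\tau^2m$. By Markov's inequality, some outcome of the rounding satisfies
\[
\|w\|_1\le16d,\qquad\|r\|_2^2\le16\tau d,\qquad \big|\{a:|\langle g_a,r\rangle|>\sqrt d\}\big|\le832\,\tau^2m .
\]
For small $\delta$ we have $16\tau\le1/8$, so $\|w\|_2\ge\sqrt{d/2}-\sqrt{d/8}=\sqrt{d/8}$ and $w\in V_d$. We also have $832\tau^2\le c_0\tau^{3/2}$. Since $x$ is good, some row $g_a\in B_{x,d,w}$ has $|\langle g_a,r\rangle|\le\sqrt d$. For this row,
\[
\langle g_a,x+v\rangle>(K-\sqrt d)+3\sqrt d-\sqrt d\ge K+1 .
\]
This proves~\eqref{eq:rigid} and completes the proof. \qed

\section{Consequences for polynomial-time algorithms}\label{sec:hardness}

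We first state the two assumptions. Let $q$ be the least prime with $q\ge n^4$. A sequence is \emph{negligible} if it is $n^{-\omega(1)}$. Algorithms may be randomized unless we say otherwise.

\begin{assumption}[Standard LWE]\label{as:lwe}
Let $k=\lceil n^{1/4}\rceil$. Let $A\in\Z_q^{n\times k}$, $s\in\Z_q^k$ and $u\in\Z_q^n$ be uniform, and let the entries of $e\in\Z^n$ be $N(0,k^2)$ variables rounded to the nearest integer, all independent. Every polynomial-time algorithm has negligible advantage in distinguishing $(A,As+e)$ from $(A,u)$.
\end{assumption}

This is decisional LWE in dimension $k$ with a polynomial modulus and polynomially many samples. Breaking it gives a worst-case algorithm for approximating the length of a shortest lattice vector within a polynomial factor, by a quantum reduction~\cite{Reg09} and also by a classical one~\cite{BLPRS13}.

\begin{assumption}[Near-optimal hardness of binary LWE]\label{as:guess}
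There is $\gamma\in(0,1/4)$ with the following property. Let $x\in\Sigma_n$ be uniform. Consider independent samples $(u,\langle u,x\rangle+\eta\bmod q)$, where $u\in\Z_q^n$ is uniform and $\eta$ is a uniform integer in $[-q/10,q/10]$. For all large $n$, every polynomial-time algorithm given $O(n)$ such samples outputs $x$ with probability at most $2^{-n}\exp(n^{1/2-\gamma})$.
\end{assumption}

\begin{remark}
Assumptions that LWE is almost optimally hard for polynomial-time algorithms were used by Canetti et al.~\cite{CCH19}; see also~\cite{ALV24}. The parameters above are our own. The best attack we know guesses all but $d$ coordinates of $x$ and solves for the others. With the algorithm of~\cite{KF15}, which takes time $2^{O(d/\log\log d)}$, it beats $2^{-n}$ by only a quasi-polynomial factor, even given polynomially many samples. Assumption~\ref{as:guess} allows a factor $\exp(n^{0.49})$.
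\end{remark}

For an algorithm $\ALG$ with values in $\Sigma_n$, let $\mu_G^{\alg}$ be the law of $\ALG(G)$ given $G$. Let $W_2(\mu,\nu)^2$ be the infimum of $\E\|X-Y\|_2^2$ over all couplings of $X\sim\mu$ and $Y\sim\nu$. Our main result on sampling is the following.

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{as:guess} holds. Consider the SBP or the ABP with any margin and any $\alpha>0$. There is $\delta=\delta(\alpha,U)>0$ such that for every polynomial-time algorithm,
\[
\lim_{n\to\infty}\P\Big(S(G)\neq\emptyset\ \text{ and }\ W_2\big(\mu_G,\mu_G^{\alg}\big)<\sqrt{\delta n}\Big)=0 .
\]
\end{theorem}

We derive it from the hardness of finding a single tight solution.

\begin{theorem}\label{thm:tight}
Suppose that Assumption~\ref{as:guess} holds with the exponent $\gamma$. In the setting of Theorem~\ref{thm:main}, every polynomial-time algorithm satisfies $\P\big(\ALG(G)\in T(G)\big)\le e^{-\Delta}$ for all large $n$.
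\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta$ and $\Dec$ from Theorem~\ref{thm:structure}. Suppose that $S(G)\ne\emptyset$, and let $(X,Y)$ be any coupling of $\mu_G$ and $\mu_G^{\alg}$. If $X\in T(G)\cap D(G)$ and $d_H(X,Y)\le\delta n$, then $\Dec(G,Y)=X$ is tight. So, given $G$, the probability that $d_H(X,Y)\le\delta n$ is at most
\[
\mu_G\big(S(G)\setminus(T(G)\cap D(G))\big)+\mu_G^{\alg}\big\{y:\Dec(G,y)\in T(G)\big\}.
\]
This bound does not depend on the coupling. Its expectation tends to zero, by Theorem~\ref{thm:structure} and by Theorem~\ref{thm:tight} applied to $G\mapsto\Dec(G,\ALG(G))$. Whenever it is at most $3/4$ we have $W_2(\mu_G,\mu_G^{\alg})^2\ge\delta n$, because $\|X-Y\|_2^2=4d_H(X,Y)$.
\end{proof}

\paragraph{From LWE samples to constraints}
We now construct the perturbation described in the introduction. Let $\Lambda(t)=\max(1-|t|,0)$ and $J=\lceil6/\gamma\rceil$. Let $\theta=\E\cos(2\pi\eta/q)$, with $\eta$ as in Assumption~\ref{as:guess}, so that $\theta\in[0.9,0.95]$. Define
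\begin{equation}\label{eq:ell}
\psi(t)=2^{-J}\sum_{j=0}^J(-1)^j\binom Jj\Lambda(t+j),\qquad
\ell(h)=1+\theta\,\psi\Big(\frac{K-h}{\eps}\Big),\qquad
L(G,x)=\prod_{a=1}^m\ell\big(\langle g_a,x\rangle\big).
\end{equation}
Since $\binom Jj\le2^{J-1}$ and $\sum_j\Lambda(t+j)\le1$, we have $1/2\le\ell\le3/2$. For $t\ge0$ only the term $j=0$ contributes to $\psi(t)$. Hence $\ell\ge1$ on $(-\infty,K]$, and $\ell\ge1+\theta2^{-J-1}$ on $[K-\eps/2,K]$. For large $n$ this gives
\begin{equation}\label{eq:L}
L(G,x)\ge e^{4\Delta}\qquad\text{for every } x\in T(G).
\end{equation}

The purpose of the $J$-th difference in~\eqref{eq:ell} is to suppress low frequencies. Let $\lambda$ be a random variable with density $(\sin\pi\lambda/\pi\lambda)^2$, for which $\E e^{2\pi\rmi\lambda t}=\Lambda(t)$. By the binomial theorem,
\begin{equation}\label{eq:fourier}
\psi(t)=\E\big[\zeta(\lambda)e^{2\pi\rmi\lambda t}\big],\qquad\text{where}\quad \zeta(\lambda)=\Big(\frac{1-e^{2\pi\rmi\lambda}}{2}\Big)^J,\quad|\zeta(\lambda)|\le\min(1,\pi|\lambda|)^J .
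\end{equation}
An LWE sample can produce any one high frequency, and we choose that frequency at random. Given $(u,b)\in\Z_q^n\times\Z_q$, the procedure $\Row(u,b)$ draws $\lambda$, sets $\xi=\lambda/\eps$, and continues as follows.
\begin{enumerate}
\item If $|\xi|<\log n$, it draws $g\sim N(0,I_n)$ and returns $g$ with probability $1/2$.
\item If $|\xi|\ge\log n$, it draws $\omega$ uniformly from $[0,1/q)^n$. Independently for each $i$, it draws $g_i$ from the set $\{z\in\R:\xi z\equiv u_i/q+\omega_i \bmod 1\}$, with probabilities proportional to $e^{-z^2/2}$. It returns $g$ with probability
\[
\tfrac12\Big(1+\re\big[\zeta(\lambda)\,e^{2\pi\rmi(\xi K-b/q)}\big]\Big).
\]
\end{enumerate}
With the remaining probability it returns nothing. For $\beta\in\Z_q$, let $R_{u,\beta}$ be the law of the vector returned by $\Row(u,\beta+\eta)$, averaged over $\eta$. This is a measure on $\R^n$ whose total mass is the probability that a vector is returned. Let $\phi$ denote the standard Gaussian density.

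\begin{lemma}\label{lem:row}
The following hold, uniformly in all arguments and in $K$.
\begin{itemize}
\item[(i)] For $x\in\Sigma_n$ and uniform $u\in\Z_q^n$, the measure $\E_uR_{u,\langle u,x\rangle}$ has total mass $\frac12+O(n^{-2})$ and density
\[
\tfrac12\big(1+O(n^{-2})\big)\,\ell\big(\langle g,x\rangle\big)\,\phi(g).
\]
\item[(ii)] If $j$ is an integer with $|j|\le n^2$, then $R_{u,\beta+j}\le(1+O(n^{-2}))\,R_{u,\beta}$.
\item[(iii)] If $(u,\beta)$ is random and $\beta$ is uniform on $\Z_q$, then $\E R_{u,\beta}$ has total mass exactly $\frac12$.
\end{itemize}
\end{lemma}

The proof is a direct computation, given in Appendix~\ref{app:row}.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
We use $\ALG$ to guess the secret in Assumption~\ref{as:guess}. Apply $\Row$ to $3m$ samples, form a matrix from the first $m$ vectors returned, and output the result of $\ALG$ on this matrix.

Fix the secret $x$. By Lemma~\ref{lem:row}(i), at least $m$ vectors are returned with probability $1-o(1)$. Given which calls return a vector, these vectors are independent with density $(1+O(n^{-2}))\ell(\langle g,x\rangle)\phi(g)$. The matrix therefore has density $(1+O(1/n))L(\cdot,x)$ with respect to the Gaussian law. With $G$ denoting a standard Gaussian matrix, the probability of a correct guess is
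\[
(1-o(1))\,2^{-n}\sum_{x\in\Sigma_n}\E\big[L(G,x)\,\mu_G^{\alg}(x)\big]\ \ge\ \tfrac12\,2^{-n}e^{4\Delta}\,\P\big(\ALG(G)\in T(G)\big),
\]
by~\eqref{eq:L}. Assumption~\ref{as:guess} bounds the left-hand side by $2^{-n}e^{\Delta}$, and the theorem follows.
\end{proof}

\paragraph{The planted model and standard LWE}
From now on we consider the SBP and use only Assumption~\ref{as:lwe}. Write $p=\P(|Z|\le\kappa)$ and $\bZ=\E|S(G)|=2^np^m$. Under the planted law $\P_{\pl}$, the point $X$ is uniform on $\Sigma_n$, and $G$ is Gaussian conditioned on $X\in S(G)$. Equivalently, for every $F\ge0$,
\begin{equation}\label{eq:planted}
\E_{\pl}F(G,X)=\frac{1}{\bZ}\,\E\sum_{x\in S(G)}F(G,x).
\end{equation}

\begin{definition}
A \emph{likelihood estimator} is a polynomial-time algorithm $Q(G,x)\ge0$ such that $\sum_{x\in\Sigma_n}\E\,Q(G,x)\le1$ for every matrix $G$. The expectation is over the internal randomness of $Q$.
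\end{definition}

The posterior probability of the planted point is $1/|S(G)|$, which is about $1/\bZ$ below capacity. The next theorem says that every likelihood estimator falls short of this value by a factor $e^{\Delta}$.

\begin{theorem}\label{thm:likelihood}
Suppose that Assumption~\ref{as:lwe} holds. Let $m$ and $\kappa$ depend on $n$, with $m/n$ and $\kappa$ in a compact subset of $(0,\infty)$. For every $\gamma\in(0,1/4)$ and every likelihood estimator $Q$, the probability
\[
\P_{\pl}\big(Q(G,X)\ge e^{-\Delta}/\bZ\big)
\]
is negligible.
\end{theorem}

We prove this at the end of the section, after deriving two corollaries. They use the following known facts, where $\disc(G)=\min_{x\in\Sigma_n}\|Gx\|_\infty$.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(i)] {\rm\cite{PX21,ALS21}} Fix $\kappa>0$ and $\alpha<\alpha_{\SAT}(\kappa)$. For every $\epsilon_0>0$ there is $M$ such that, for large $n$, we have $n^{-M}\le|S(G)|/\bZ\le n^M$ with probability at least $1-\epsilon_0$.
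\item[(ii)] {\rm\cite{Alt23}} For fixed $\kappa>0$ there is $C$ such that $S(G)\ne\emptyset$ whp if $m\le\alpha_{\SAT}(\kappa)n-C\log n$. For fixed $\alpha>0$, define $\kappa_*$ by $\alpha_{\SAT}(\kappa_*)=\alpha$. There is $C$ such that $\disc(G)\le\kappa_*\sqrt n+C(\log n)/\sqrt n$ whp.
\end{itemize}
\end{lemma}

\begin{corollary}\label{cor:search}
Suppose that Assumption~\ref{as:lwe} holds, and let $\ALG$ run in polynomial time.
\begin{itemize}
\item[(i)] Fix $\kappa,C>0$ and let $m\ge\alpha_{\SAT}(\kappa)n-C\log n$. Then $\P(\ALG(G)\in S(G))$ is negligible.
\item[(ii)] Fix $\alpha>0$ and let $m=\lfloor\alpha n\rfloor$. Then whp $\|G\,\ALG(G)\|_\infty>\disc(G)+1/\sqrt n$.
\end{itemize}
\end{corollary}

\begin{proof}
We show that $\P(\ALG(G)\in S(G))$ is negligible whenever $\kappa$ stays in a compact subset of $(0,\infty)$ and $\bZ\le n^{O(1)}$. For those $n$ with $\bZ<e^{-\Delta}$ this is Markov's inequality. For the others, $m/n$ stays in a compact subset of $(0,\infty)$ and $e^{-\Delta}/\bZ\le1$. Apply Theorem~\ref{thm:likelihood} to $Q(G,x)=\one\{\ALG(G)=x\}$. It shows that $\P_{\pl}(\ALG(G)=X)$ is negligible. By~\eqref{eq:planted},
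\[
\P\big(\ALG(G)\in S(G)\big)=\bZ\cdot\P_{\pl}\big(\ALG(G)=X\big),
\]
which is then negligible as well. In part (i) we have $\bZ\le p^{-C\log n}=n^{O(1)}$. In part (ii), take $\kappa=\kappa_*+(C+1)(\log n)/n$, with $C$ from Lemma~\ref{lem:known}(ii). Again $\bZ\le n^{O(1)}$, and whp every $x$ with $\|Gx\|_\infty\le\disc(G)+1/\sqrt n$ belongs to $S(G)$.
\end{proof}

We next consider the two families of samplers discussed in~\cite{EG25}. A \emph{sequential sampler} draws the coordinates of its output one at a time. The probability of each value is computed from $G$ and the earlier coordinates by a deterministic polynomial-time rule.

A \emph{diffusion sampler} imitates the process $Y_t=tX+B_t$, where $X\sim\mu_G$ and $B$ is a Brownian motion in $\R^n$. In its own filtration, this process has drift $\E[X\mid G,Y_t]$. The sampler uses a grid $0=t_0<\dots<t_N$, with $N$ and $t_N$ polynomial in $n$ and $t_N\ge3\log n$. On $[t_j,t_{j+1})$ it replaces the drift by $f(G,t_j,Y_{t_j})\in[-1,1]^n$, for a deterministic polynomial-time function $f$. It outputs $\sign(Y_{t_N})$.

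\begin{corollary}\label{cor:samplers}
Suppose that Assumption~\ref{as:lwe} holds. Fix $\kappa>0$, $0<\alpha<\alpha_{\SAT}(\kappa)$ and $\gamma\in(0,1/4)$, and condition on $S(G)\ne\emptyset$.
\begin{itemize}
\item[(i)] For every sequential sampler, the total variation distance between $\mu_G^{\alg}$ and $\mu_G$ tends to $1$ in probability.
\item[(ii)] For every diffusion sampler, the total variation distance between the law of its path and the law of $Y$, given $G$, tends to $1$ in probability. Moreover, for large $n$,
\begin{equation}\label{eq:drift}
\sum_{j<N}\int_{t_j}^{t_{j+1}}\E\,\big\|\E[X\mid G,Y_t]-f(G,t_j,Y_{t_j})\big\|_2^2\,\rmd t\ \ge\ n^{1/2-\gamma}.
\end{equation}
\end{itemize}
\end{corollary}

\begin{proof}
Let $X\sim\mu_G$. We claim that every likelihood estimator satisfies
\begin{equation}\label{eq:null}
Q(G,X)<e^{-\Delta}\mu_G(X)\qquad\text{whp}.
\end{equation}
By~\eqref{eq:planted}, the probability that the inequality in~\eqref{eq:null} fails while $n^{-M}\le|S(G)|/\bZ\le n^M$ is at most $n^M\,\P_{\pl}(Q(G,X)\ge n^{-M}e^{-\Delta}/\bZ)$. This tends to zero by Theorem~\ref{thm:likelihood}, applied with $\gamma/2$ in place of $\gamma$. Lemma~\ref{lem:known}(i) now gives the claim.

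For a sequential sampler, $Q(G,x)=\mu_G^{\alg}(x)$ is a product of $n$ computable factors, so it is a likelihood estimator. By~\eqref{eq:null}, whp there is a set of $\mu_G$-measure $1-o(1)$ whose $\mu_G^{\alg}$-measure is at most $e^{-\Delta}$. This proves (i).

For (ii), let $P_x$ be the law of $(tx+B_t)_{t\le t_N}$, let $P_G=\sum_x\mu_G(x)P_x$, and let $\widehat P_G$ be the law of the path of the sampler. The density $\rmd\widehat P_G/\rmd P_x$ is an explicit function of the values of the path on the grid. Define
\[
Q(G,x)=\one\{\sign(Y_{t_N})=x\}\,\frac{\rmd\widehat P_G}{\rmd P_x}(Y),\qquad Y\sim P_x .
\]
Its mean is $\mu_G^{\alg}(x)$, so it is a likelihood estimator. Since $P_G\ge\mu_G(x)P_x$, we have $\rmd\widehat P_G/\rmd P_x\ge\mu_G(x)\,\rmd\widehat P_G/\rmd P_G$. Also $\sign(Y_{t_N})=X$ with probability at least $1-ne^{-t_N/2}\to1$. Hence~\eqref{eq:null} gives $(\rmd\widehat P_G/\rmd P_G)(Y)<e^{-\Delta}$ whp for $Y\sim P_G$, which proves the first statement. The positive part of $\log(\rmd\widehat P_G/\rmd P_G)(Y)$ has mean at most $1$, so $\E\,\mathrm{KL}(P_G\|\widehat P_G)\ge(1-o(1))\Delta-1$. By Girsanov's theorem, the left-hand side of~\eqref{eq:drift} equals $2\,\E\,\mathrm{KL}(P_G\|\widehat P_G)$.
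\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:likelihood}]
We build a polynomial-time test whose input is a list of $n^3$ vectors in $\Z_q^n$. The test draws $X$ uniformly from $\Sigma_n$ and performs one \emph{trial} for each input vector $u$. In a trial it draws a fresh $\eta$ and runs $\Row(u,\langle u,X\rangle+\eta)$. If a vector $g$ is returned, the test \emph{keeps} it with probability
\[
\one\{|\langle g,X\rangle|\le K\}\,\big/\,\ell\big(\langle g,X\rangle\big).
\]
This is at most $1$, because $\ell\ge1$ on $(-\infty,K]$. Let $G$ consist of the first $m$ vectors kept. The test accepts if
\begin{itemize}
\item[(T1)] at least $(p/2-2/n)\,n^3$ vectors are kept, and
\item[(T2)] $X\in T(G)$ and $Q(G,X)\ge e^{-\Delta}/\bZ$.
\end{itemize}
For large $n$, condition (T1) ensures that $G$ is defined.

\emph{Uniform inputs.} Suppose that the input vectors are independent and uniform. By Lemma~\ref{lem:row}(i), given $X$, a trial keeps a vector according to the density
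\[
\tfrac12\big(1+O(n^{-2})\big)\,\one\{|\langle g,X\rangle|\le K\}\,\phi(g),
\]
whose mass is $p/2+O(n^{-2})$. By Hoeffding's inequality, (T1) fails with probability at most $e^{-2n}$. Given $X$ and which trials keep a vector, the law of $G$ is its planted law up to a factor $1+O(1/n)$. Under $\P_{\pl}$, the number of rows with $\langle g_a,X\rangle\ge K-\eps/2$ is binomial with mean at least $cn^{1/2-\gamma/2}$. So $\P_{\pl}(X\notin T(G))\le e^{-\Delta}$ by Chernoff's bound. Therefore
\begin{equation}\label{eq:uniform}
\P(\text{accept})\ge\tfrac12\Big(\P_{\pl}\big(Q(G,X)\ge e^{-\Delta}/\bZ\big)-e^{-\Delta}\Big).
\end{equation}

\emph{LWE inputs.} Now suppose that each input vector is $u=As+e$ as in Assumption~\ref{as:lwe}, with the same $A$ in all trials and a fresh pair $(s,e)$ in each. We may condition every entry of every $e$ to lie in $[-n,n]$, which changes probabilities by at most $e^{-n}$. The event $A^\top X=0$ has probability $q^{-k}$.

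Fix $A$. For $\sigma\in\Z_q^k\setminus\{0\}$ define
\[
\bR_\sigma=2\,\E_{s,e}\,R_{As+e,\,\langle s,\sigma\rangle}.
\]
Since $\langle s,\sigma\rangle$ is uniform on $\Z_q$, this is a probability measure by Lemma~\ref{lem:row}(iii). Suppose that $X=x$ and $A^\top x=\sigma$. Then $\langle u,x\rangle=\langle s,\sigma\rangle+\langle e,x\rangle$, and $|\langle e,x\rangle|\le n^2$. By Lemma~\ref{lem:row}(ii), a trial keeps a vector according to a measure which is at most
\[
\tfrac12\big(1+O(n^{-2})\big)\,\ell\big(\langle g,x\rangle\big)^{-1}\,\bR_\sigma(\rmd g).
\]
The point is that $\bR_\sigma$ depends on $x$ only through $\sigma$, which takes at most $q^k$ values.

If a trial keeps a vector with probability less than $p/2-3/n$, then (T1) has probability at most $e^{-2n}$. Otherwise, given which trials keep a vector, the law of $G$ is at most
\[
\Big(\frac{1+O(n^{-2})}{p-6/n}\Big)^mL(G,x)^{-1}\,\bR_\sigma^{\otimes m}(\rmd G)\ \le\ C\,p^{-m}L(G,x)^{-1}\,\bR_\sigma^{\otimes m}(\rmd G).
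\]
By~\eqref{eq:L}, condition (T2) implies $L(G,x)^{-1}\le e^{-4\Delta}\le e^{-3\Delta}\,\bZ\,Q(G,x)$. Since $\bZ=2^np^m$, these values of $x$ contribute at most
\[
C e^{-3\Delta}\sum_{\sigma\ne0}\int\sum_{x\,:\,A^\top x=\sigma}\E\,Q(G,x)\ \bR_\sigma^{\otimes m}(\rmd G)\ \le\ Cq^ke^{-3\Delta}
\]
to the acceptance probability. As $\gamma<1/4$, we have $k\log q=o(\Delta)$. Averaging over $A$, we obtain
\begin{equation}\label{eq:lossy}
\P(\text{accept})\le e^{-n}+q^{-k}+e^{-2n}+e^{-2\Delta}=O\big(e^{-n^{1/4}}\big).
\end{equation}

\emph{Conclusion.} Given $A$, one can generate vectors of both kinds. Replacing the input vectors one at a time shows that the two acceptance probabilities differ by at most $n^3\,\mathrm{Adv}$, where $\mathrm{Adv}$ is the advantage of a polynomial-time algorithm in Assumption~\ref{as:lwe}. By~\eqref{eq:uniform} and~\eqref{eq:lossy},
\begin{equation}\label{eq:final}
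\P_{\pl}\big(Q(G,X)\ge e^{-\Delta}/\bZ\big)\le2n^3\,\mathrm{Adv}+O\big(e^{-n^{1/4}}\big),
\end{equation}
which is negligible.
\end{proof}

\begin{remark}
Suppose that the advantage in Assumption~\ref{as:lwe} is at most $\exp(-n^c)$ for some $c\in(0,1/4]$, as is the case if LWE is subexponentially hard. Then~\eqref{eq:final} allows us to replace $C\log n$ in Corollary~\ref{cor:search}(i) by any $o(n^c)$.
\end{remark}

\appendix

\section{The law of a generated row}\label{app:row}

We prove Lemma~\ref{lem:row}. The noise $\eta$ is symmetric, so $\E e^{-2\pi\rmi\eta/q}=\theta$. When $|\xi|\ge\log n$, the probability that $\Row(u,\beta+\eta)$ returns its vector, averaged over $\eta$, is therefore
\begin{equation}\label{eq:accept}
\tfrac12\Big(1+\theta\re\big[\zeta(\lambda)\,e^{2\pi\rmi(\xi K-\beta/q)}\big]\Big).
\end{equation}
This is the only place where $\beta$ enters. The expression~\eqref{eq:accept} is at least $(1-\theta)/2\ge1/40$. Replacing $\beta$ by $\beta+j$ changes it by at most $\pi|j|/q\le\pi n^{-2}$, which proves (ii). It depends on neither $u$ nor $g$, and its average over $\beta\in\Z_q$ is $1/2$, which proves (iii).

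For (i), first fix $\lambda$ with $|\xi|\ge\log n$. The variables $u_i/q+\omega_i$ are independent and uniform modulo $1$. So the $g_i$ are independent with density $\phi(z)/\Theta(z)$, where
\[
\Theta(z)=\frac1{|\xi|}\sum_{j\in\Z}\phi(z+j/\xi)=\sum_{j\in\Z}e^{-2\pi^2\xi^2j^2}e^{2\pi\rmi j\xi z}=1+O(n^{-3})
\]
by Poisson summation. Thus $g$ has density $(1+O(n^{-2}))\phi(g)$. Since $x$ has integer entries,
\[
\langle u,x\rangle/q\equiv\xi\langle g,x\rangle-\langle\omega,x\rangle\pmod 1,\qquad|\langle\omega,x\rangle|\le n^{-3}.
\]
With $\beta=\langle u,x\rangle$, the probability~\eqref{eq:accept} is therefore
\begin{equation}\label{eq:accept2}
\tfrac12\Big(1+\theta\re\big[\zeta(\lambda)\,e^{2\pi\rmi\lambda(K-\langle g,x\rangle)/\eps}\big]\Big)+O(n^{-2}).
\end{equation}
If instead $|\xi|<\log n$, then $g$ has density $\phi$ and is returned with probability $1/2$. This also agrees with~\eqref{eq:accept2}, because $|\zeta(\lambda)|\le(\pi\eps\log n)^J=O(n^{-2})$ by the choice of $J$. We now average over $\lambda$ and use~\eqref{eq:fourier}. The resulting density is $\big(\frac12\ell(\langle g,x\rangle)+O(n^{-2})\big)\phi(g)$, which has the stated form because $\ell\ge1/2$.

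It remains to compute the total mass. For $g\sim N(0,I_n)$ we have $\langle g,x\rangle\sim N(0,n)$. Using~\eqref{eq:fourier} and splitting at $|\lambda|=\eps$,
\[
\Big|\E\,\psi\Big(\frac{K-\langle g,x\rangle}{\eps}\Big)\Big|\le\E\Big[|\zeta(\lambda)|\,e^{-2\pi^2n\lambda^2/\eps^2}\Big]\le(\pi\eps)^J+e^{-2\pi^2n}=O(n^{-2}).
\]
Hence $\E\,\ell(\langle g,x\rangle)=1+O(n^{-2})$, and the total mass is $\frac12+O(n^{-2})$. \qed

\end{document}
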